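\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} (#2)\par\nopagebreak\smallskip}

\begin{document}
\title[Infinitely generated homology of $\IA_n$]{Infinitely generated homology groups of the IA-automorphism group of a free group}
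\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\IA_n$ be the group of automorphisms of a free group of rank $n \geq 3$ which act trivially on its abelianization. We prove that $H_k(\IA_n,\Z)$ has infinite rank for every $k$ from $n-1$ up to the cohomological dimension $2n-3$. For the image of $\IA_n$ in the outer automorphism group, the same holds for $n-1 \leq k \leq 2n-4$; the case $k=2n-4$ is a theorem of Bestvina, Bux and Margalit. In particular, neither group is of type $\mathrm{FP}_{n-1}$. The homology is detected by a secondary class of degree $n-1$, which exists because a component of the first Johnson homomorphism vanishes where the Jacobian of a graph splits.
\end{abstract}
\maketitle

\section{Introduction}\label{S-Int}

Let $F_n$ be the free group on $x_1,\ldots,x_n$, and let $H$ be its abelianization, with the corresponding basis $e_1,\ldots,e_n$. We write $\IA_n$ and $\IO_n$ for the kernels of the actions of $\mathrm{Aut}\,F_n$ and $\mathrm{Out}\,F_n$ on $H$. The homology of these groups measures the difference between the twisted (co)homology of $\mathrm{Aut}\,F_n$ or $\mathrm{Out}\,F_n$ and that of $\GL(n,\Z)$.

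In degree one it is well understood. Magnus \cite{Mag} proved that $\IA_n$ is finitely generated. By work of Cohen--Pakianathan, Farb and Kawazumi (see \cite{Kaw}), the first Johnson homomorphism identifies $H_1(\IA_n,\Z)$ with $V:=H^*\otimes\Lambda^2H$, and Satoh \cite{Sat} computed $H^1(\mathrm{Aut}\,F_n,V)$ for $n\geq5$. Day and Putman \cite{DaP} showed that $H_2(\IA_n,\Z)$ is finitely generated as a $\GL(n,\Z)$-module. For $n$ large compared with $k$, Church and Farb \cite{ChF} and Habiro and Katada \cite{HaK} formulated conjectures on the $k$-th rational (co)homology in terms of finite-dimensional representations of $\GL(n,\Z)$.

On the other hand, the total homology is not finitely generated for $n\geq3$. This can be seen from the Euler characteristic of $\mathrm{Out}\,F_n$ (Smillie--Vogtmann \cite{SmV}, Borinsky--Vogtmann \cite{BoV}), but that argument does not locate a degree. Krsti\'c and McCool \cite{KrM} proved that $\IA_3$ has no finite presentation. Bestvina, Bux and Margalit \cite{BB1} proved that $\IO_n$ has cohomological dimension $2n-4$, and that $H_{2n-4}(\IO_n,\Z)$ is infinitely generated. To our knowledge, infinite generation has not been established for either group in any degree below $2n-4$.

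More is known for the Torelli group $\mathcal{I}_g$ of a closed surface of genus $g$. Its homology is infinitely generated in the top degree $3g-5$ by \cite{BB2}, and in all degrees $2g-3\leq k\leq 3g-6$ by a theorem of Gaifullin \cite{Ga1}. Recently Gaifullin \cite{Ga2} also proved finite generation for $k\leq g-2$.

In this paper we show that the homology of $\IA_n$ is infinitely generated in the whole upper half of its range of degrees. Put $A:=\Z e_1\oplus\cdots\oplus\Z e_{n-1}$. We embed $A$ in $\GL(n,\Z)$ by letting $h\in A$ fix $A$ pointwise and send $e_n$ to $e_n+h$. Thus the Laurent polynomial ring $\Z[A]$ acts on the homology of $\IA_n$ and $\IO_n$.

\begin{thrm}[$=$ Theorem \ref{T-main}]\label{T-I}
Let $n\geq3$. Each of the groups
\[\begin{split}
 & H_k(\IA_n,\Z), \qquad n-1\leq k\leq 2n-3, \\
 & H_k(\IO_n,\Z), \qquad n-1\leq k\leq 2n-4
\end{split}\]
contains a free $\Z[A]$-module of rank one. In particular, it has infinite rank as an abelian group.
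\end{thrm}

The upper bounds are the cohomological dimensions. The lower bound is sharp for $n=3$ by the theorem of Magnus. We expect it to be sharp for all $n$, but the degrees $2\leq k\leq n-2$ are not treated here.

\begin{coro}[$=$ Corollary \ref{C-FP}]
Let $n\geq3$, and let $\Gamma$ be a subgroup of $\IA_n$ or $\IO_n$ which has finite index or contains a term of the lower central series. Then $H_k(\Gamma,\Q)$ is infinite-dimensional for some $k\leq n-1$. Hence $\Gamma$ is not of type $\mathrm{FP}_{n-1}$, even over $\Q$.
\end{coro}

Theorem \ref{T-I} also limits every stability statement for $\IA_n$. For $k\geq2$, a stable range in which $H_k(\IA_n,\Q)$ is finite-dimensional cannot begin before $n=k+2$.

The proof uses the inner product on the first homology of a metric graph. The condition that $e_n$ be orthogonal to $A$ consists of $n-1$ equations, and defines a closed subset $Z$ of a classifying space of $\IO_n$. Outside $Z$ there is an angular class of degree $n-2$. On $Z$, one component of the Johnson homomorphism vanishes. Together they define a class $\Omega$ of degree $n-1$ on the whole space, and a given cycle is seen by only finitely many $A$-translates of $\Omega$. Most of the work is to show that the products of $\Omega$ with up to $n-3$ further Johnson classes are non-zero. We do this by building cycles in families of graphs, one edge at a time.

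The idea of extracting infinitely generated homology from the locus of reducible period matrices goes back to Mess \cite{Mes} and Hain \cite{Hai}, for surfaces of genus two and three. Baker \cite{Bak} used the period map of graphs to study $\IO_3$. Our families of graphs extend the toy model of \cite{BB1}, in which the ends of edges move on a fixed rose with two petals.

The paper is organized as follows. Section \ref{S-Pre} contains the background and two lemmas on local systems. The cohomology classes are defined in Section \ref{S-Cla}. In Section \ref{S-Hom} we construct the cycles and prove Theorem \ref{T-I}. Consequences are drawn in Section \ref{S-App}.

\tableofcontents

\section{Preliminaries}\label{S-Pre}

\subsection{Notation and conventions}

We fix $n\geq3$.
\begin{itemize}
\item Automorphisms act from the left. For an abelian group $M$, we write $M_\R:=M\otimes\R$.
\item A \emph{circuit} in a graph is an embedded circle. Oriented circuits represent primitive homology classes, and these generate the first homology.
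\item Homology relative to a map which need not be injective means the homology of its mapping cone. For example, $H_1(X,v\sqcup w)$ is formed with two points even if $v=w$.
\item The fibre of a local system $L$ at a point $v$ is written $L(v)$. The same symbol denotes the pull-back of $L$ along a section $v$.
\item $Y$ is the rose with vertex $o$ and two petals $x_1$, $x_2$ of length one, and $\Pi:=H_1(Y,\Z)=\Z e_1\oplus\Z e_2$. Its universal abelian cover $\widetilde Y$ is the square grid in $\Pi_\R$.
\end{itemize}

\subsection{The Johnson homomorphism}

The first Johnson homomorphism $\tau_1:\IA_n\to\mathrm{Hom}(H,\Lambda^2H)$ sends $\sigma$ to the map
\[ [x]\longmapsto x^{-1}\sigma(x)\in [F_n,F_n]/[F_n,[F_n,F_n]]=\Lambda^2H. \]
For $3\leq i\leq n$, let $\beta_i(\sigma)$ be the coefficient of $e_1\wedge e_2$ in $\tau_1(\sigma)(e_i)$. If $\sigma$ is inner, then $\tau_1(\sigma)(e_i)\in e_i\wedge H$, and so $\beta_i(\sigma)=0$. Thus we have classes
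\[ \beta_3,\ldots,\beta_n\in H^1(\IO_n,\Z). \]

\subsection{The Torelli space}

Let $\mathcal{X}_n$ be the unprojectivized Outer space. A point of $\mathcal{X}_n$ is a finite connected metric graph $X$ without vertices of valence one, together with an isomorphism $\pi_1(X)\cong F_n$ up to conjugation. Separating edges are allowed. The space $\mathcal{X}_n$ is metrizable and contractible, and $\mathrm{Out}\,F_n$ acts properly on it \cite{CuV}. The graphs which become $X$ after collapsing a forest and changing lengths form a neighbourhood of $X$.

Since $\IO_n$ is torsion-free \cite{BaT}, the quotient $\cT_n:=\mathcal{X}_n/\IO_n$ is a $K(\IO_n,1)$. A point of $\cT_n$ is a metric graph $X$ with an identification $H_1(X,\Z)=H$. The group $\GL(n,\Z)$ acts by changing the identification, and this induces the conjugation action on $H_*(\IO_n,\Z)$. Each $X\in\cT_n$ gives a positive definite inner product
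\[ (v,w)_X:=\sum_{E}\mathrm{length}(E)\,v_Ew_E \]
on $H_\R$, where $v_E$ is the coefficient of the edge $E$ in the cycle $v$. It depends continuously on $X$.

\subsection{Local systems}\label{Ss-Loc}

Let $R:=\Q[\Pi^{n-2}]$. We number the factors of $\Pi^{n-2}$ from $3$ to $n$, and let $\theta_i:\Pi\to R^\times$ be the inclusion of the $i$-th one. Put $\chi:=\theta_n$. Let $\p$ be the kernel of the homomorphism $R\to\Q[\Pi]$ which makes $\theta_3,\ldots,\theta_{n-1}$ trivial. We work over the local ring
\[ \cO:=R_\p, \]
with maximal ideal $\m$. Modulo $\m$, the characters $\theta_3,\ldots,\theta_{n-1}$ are trivial, whereas $\chi(e_1)\neq1$ and $\chi(e_2)\neq1$.

A principal $\Pi$-covering and a character $\varphi:\Pi\to\cO^\times$ determine a local system $L_\varphi$ of free $\cO$-modules of rank one. Its fibre is generated by the points $t$ of the fibre of the covering, with the relations $[t+h]=\varphi(h)[t]$. On $Y$ we use the covering $\widetilde Y$. The origin and the boundary of the unit square in $\widetilde Y$ give cycles
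\[ c^0\in Z_0(Y,L_\varphi), \qquad c^1\in Z_1(Y,L_\varphi) \]
for every $\varphi$.

We call a local system of finitely generated free $\cO$-modules \emph{residually unipotent} if its reduction modulo $\m$ has a filtration with constant quotients. This property is preserved by tensor products and by kernels of surjections.

\begin{lem}\label{L-van}
Let $\varphi$ and $\psi$ be characters, each congruent to $\chi$ or $\chi^{-1}$ modulo $\m$. Let $\mathcal{N}$ be residually unipotent on $Y$ or on $Y\times Y$. Then
\[ H_0(Y,L_\varphi\otimes\mathcal{N})=0, \qquad H_d(Y\times Y,(L_\varphi\boxtimes L_\psi)\otimes\mathcal{N})=0 \quad (d=0,1). \]
Moreover, $H_1(Y,L_\varphi)$ is free over $\cO$ with basis $c^1$.
\end{lem}

\begin{proof}
The cellular complex of $Y$ with coefficients in $L_\varphi$ is $\cO^2\to\cO$, with entries $\varphi(e_1)-1$ and $\varphi(e_2)-1$. Both are units, and $c^1=(1-\varphi(e_2),\varphi(e_1)-1)$. This proves the last assertion. With the K\"unneth formula and the filtration of $\mathcal{N}$, it also proves the vanishing after the coefficients are reduced modulo $\m$. The cellular complexes consist of finitely generated free $\cO$-modules, so Nakayama's lemma gives the vanishing over $\cO$.
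\end{proof}

Let $X$ be a connected graph with a principal $\Pi$-covering, and let $v,w\in X$. An element $\gamma$ of $H_1(X,v\sqcup w;L_\varphi)$ is a twisted $1$-chain from $v$ to $w$. We write its boundary as
\[ \ep'(\gamma)-\ep(\gamma), \qquad \ep(\gamma)\in L_\varphi(v), \quad \ep'(\gamma)\in L_\varphi(w). \]
The map $\ep$ is onto. The relative homology is computed by a surjection between two free modules. Hence it is concentrated in degree one, is projective, and commutes with change of coefficients. If $\varphi\equiv1$ modulo $\m$, then $\ep\equiv\ep'$, and the reduction of the module is an extension of $\cO/\m$ by $H_1(X,\cO/\m)$.

By a \emph{family of graphs} we mean a map whose fibres are connected graphs, and which is locally trivial up to fibre homotopy equivalence.

\begin{lem}\label{L-sli}
Let $\pi:\mathcal{E}\to B$ be a family of graphs with sections $v$ and $w$, and with a principal $\Pi$-covering of $\mathcal{E}$. Let $\cF$ be the local system on $B$ with fibres $H_1(\pi^{-1}(b),v\sqcup w;L_\varphi)$. For every local system $M$ on $B$ and every $z\in H_d(B,M\otimes\cF)$, we have
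\[ w_*(\ep' z)=v_*(\ep z) \quad\text{in}\quad H_d(\mathcal{E},\pi^*M\otimes L_\varphi). \]
\end{lem}

\begin{proof}
The Serre spectral sequence of the map $v\sqcup w:B\sqcup B\to\mathcal{E}$ over $B$ has one row. It gives
\[ H_{d+1}(\mathcal{E},B\sqcup B;\pi^*M\otimes L_\varphi)\cong H_d(B,M\otimes\cF). \]
Up to a common sign, the connecting homomorphism sends $z$ to $(-\ep z,\ep'z)$. This class dies in $\mathcal{E}$ by exactness.
\end{proof}

\section{Construction of cohomology classes}\label{S-Cla}

\subsection{The splitting locus}

Define
\[ f:\cT_n\to A_\R^*, \qquad f(X)(a):=(e_n,a)_X, \]
and put $Z:=f^{-1}(0)$. The next lemma is a form of the well-known relation between orthogonal splittings of the lattice of flows and blocks of a graph (cf.\ \cite{BHN}).

\begin{lem}\label{L-spl}
A point $X\in\cT_n$ lies in $Z$ if and only if the class of every circuit belongs to $A\cup\{\pm e_n\}$. In this case $e_n$ is represented by a circuit. In particular, membership in $Z$ does not depend on the lengths of the edges.
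\end{lem}

\begin{proof}
Let $X\in Z$, and write a circuit as $v+w$ with $v\in\Z e_n$ and $w\in A$. For each edge $E$, the integers $v_E$ and $w_E$ satisfy $|v_E+w_E|\leq1$, so $v_Ew_E\leq0$. Since $(v,w)_X=0$, the supports of $v$ and $w$ are disjoint. Both are then contained in the circuit, and so $v=0$ or $w=0$. The condition follows, because circuits are primitive.

Conversely, assume the condition. As circuits generate $H$, some circuit $C$ represents $e_n$, and the others generate $A$. If another circuit shared an edge with $C$, it would contain an arc meeting $C$ exactly in its two distinct end points. Then $C$ would be the difference of two other circuits, and $e_n$ would lie in $A$. Hence $C$ is orthogonal to all other circuits.
\end{proof}

\begin{lem}\label{L-u}
There is a continuous map $u:\cT_n\to\R/\Z$ which represents $\beta_n$ and vanishes on $Z$.
\end{lem}

\begin{proof}
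Let $x\in F_n$ have homology class $e_n$. Setting $x_3=\cdots=x_n=1$ turns $x$ into an element of $[F_2,F_2]$. Let $\lambda(x)$ be its image in $[F_2,F_2]/[F_2,[F_2,F_2]]=\Z$. This integer depends only on the conjugacy class of $x$, and
\[ \lambda(\sigma(x))=\lambda(x)+\beta_n(\sigma) \qquad (\sigma\in\IA_n). \]

Let $\widetilde Z\subset\mathcal{X}_n$ be the preimage of $Z$. For $X\in\widetilde Z$, the circuit representing $e_n$ determines a conjugacy class in $F_n$, and hence an integer $\lambda(X)$. Suppose that $X'\in\widetilde Z$ collapses to $X$ along a forest. The circuit of $X'$ maps to a closed edge path of class $e_n$ which crosses no edge twice. Such a path is the circuit of $X$. Thus $\lambda$ is locally constant on $\widetilde Z$.

Let $\IO_n$ act on $\R$ by translation through $\beta_n$. Then $\lambda$ is a section, over the closed set $Z$, of the affine line bundle $\mathcal{X}_n\times_{\IO_n}\R\to\cT_n$. By the Tietze theorem and a partition of unity, it extends to $\cT_n$. We take $u$ to be the reduction of the extension modulo $\Z$.
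\end{proof}

\subsection{The secondary class}

Let $W$ be an oriented real vector space of dimension $m\geq2$. For $0\neq w\in W$, the ray $\R_{>0}w\times\{1/2\}$ is a closed submanifold of codimension $m$ in
\[ (W\times\R/\Z)\setminus\{(0,1/2)\}. \]
Its dual class in $H^m(-,\Z)$ is independent of $w$, since $W\setminus\{0\}$ is connected.

We call a pair $(F,u)$ of maps from a space to $W$ and to $\R/\Z$ \emph{admissible} if it never takes the value $(0,1/2)$. For such a pair, $\Omega(F,u)$ denotes the pull-back of the dual class of the ray. It is invariant under homotopies through admissible pairs. It vanishes if $F$ misses some ray $\R_{>0}w$.

By Lemma \ref{L-u}, the pair $(f,u)$ on $\cT_n$ is admissible. For $0\leq j\leq n-3$ we put
\[ \beta^{(j)}:=\beta_3\cup\cdots\cup\beta_{j+2}, \qquad \Omega_j:=\Omega(f,u)\cup\beta^{(j)}\in H^{n-1+j}(\IO_n,\Z), \]
where $\beta^{(0)}=1$.

\subsection{A finiteness property}

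\begin{lem}\label{L-fin}
If $z\in H_{n-1+j}(\IO_n,\Z)$ satisfies $\langle\Omega_j,z\rangle\neq0$, then $z$ generates a free $\Z[A]$-module.
\end{lem}

\begin{proof}
Let $K\subset\cT_n$ be compact. For $X\in K$ and $h\in A$, we have
\[ f(h\cdot X)(h)=(e_n,h)_X-(h,h)_X. \]
For all but finitely many $h$, this is negative on the whole of $K$. Then $f$ misses a ray on $h\cdot K$, and $\Omega_j$ vanishes there. Therefore
\[ y\longmapsto\sum_{h\in A}\langle\Omega_j,h\cdot y\rangle\,[-h] \]
is a well-defined $\Z[A]$-linear map $H_{n-1+j}(\IO_n,\Z)\to\Z[A]$. The image of $z$ is non-zero, and $\Z[A]$ is a domain.
\end{proof}

\section{The homology groups}\label{S-Hom}

\begin{thm}\label{T-main}
For $n\geq3$, the group $H_k(\IO_n,\Z)$ with $n-1\leq k\leq 2n-4$, and the group $H_k(\IA_n,\Z)$ with $n-1\leq k\leq 2n-3$, contain a free $\Z[A]$-module of rank one.
\end{thm}

By Lemma \ref{L-fin}, the task is to find a cycle on which $\Omega_j$ is non-zero. In Step I we build a parameter space of graphs. In Step II we construct a cycle in it, with coefficients in $\cO$, whose intersection with a certain slice is a torus. In Step III we clear denominators and compute on this torus. Steps IV and V show that the value of $\Omega_j$ can be read off from the slice.

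\medskip

\textit{Proof of Theorem \ref{T-main}.}
Fix $j$ with $0\leq j\leq n-3$. For $3\leq i\leq n-1$, put $d_i:=1$ if $i\leq j+2$, and $d_i:=0$ otherwise.

\step{I}{The parameter spaces.}

We consider graphs $X_i=Y\cup E_3\cup\cdots\cup E_i$, where $X_2=Y$ and the edge $E_i$ is attached to two points of $X_{i-1}$. Let
\[ \widetilde X_i\longrightarrow\widehat X_i\longrightarrow X_i \]
be the coverings of $X_i$, based at $o$, with groups $H_1(X_i,\Z)$ and $H_1(X_i,\Z)/\Pi$. The first arrow is a principal $\Pi$-covering, so the local systems $L_\varphi$ are defined on $\widehat X_i$. We have inclusions $Y=\widehat X_2\subset\widehat X_3\subset\cdots$.

The attaching data for $E_i$ will be a pair $(q,p)$ of points of $\widehat X_{i-1}$. The edge runs from the image of $q$ to the image of $p$. Paths in $\widehat X_{i-1}$ from $o$ to $q$ and from $p$ to $o$ close up $E_i$ to a loop in $X_i$. Its class $\bar e_i\in H_1(X_i,\Z)/\Pi$ is independent of the paths. The lifts of $\bar e_i$ to $H_1(X_i,\Z)$ correspond to the lifts $(\tilde q,\tilde p)$ of $(q,p)$ to $\widetilde X_{i-1}$, modulo simultaneous translation by $\Pi$. Hence the local system associated with these lifts and the character $\theta_i$ is
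\begin{equation}\label{eq-lift}
 L_{\theta_i}(q)\otimes L_{\theta_i^{-1}}(p).
\end{equation}

For $2\leq i\leq n-1$, we now define a space $B_i$, a family of graphs $X_i$ over it, and a section $Q_i$ of the family $\widehat X_i$. Start with $B_2:=Y$, the constant family $Y$, and $Q_2(b):=b$. Let
\[ D:=(Y\times[0,1])\cup(Y\times Y) \]
be the mapping cylinder of the diagonal, in which $(y,1)$ is identified with $(y,y)$. Its points are written $(y,s)$ or $(y,y')$. Given $B_{i-1}$, put
\[ U:=\{(b,q,p)\mid b\in B_{i-1},\ q,p\in\widehat X_{i-1}(b)\}, \]
and let $V_+$ and $V_-$ be two copies of $B_{i-1}\times D$. On $U$ the attaching data for $E_i$ are $(q,p)$. On $V_+$ they are $(Q_{i-1}(b),y)$, and on $V_-$ they are $(y,Q_{i-1}(b))$. We glue the end $s=0$ of $V_\pm$ to $U$ by these data, and set
\[ B_i:=V_-\cup U\cup V_+. \]

On $U$ we put $Q_i:=Q_{i-1}(b)$. On $V_\pm$ we start from $Q_{i-1}(b)$ and follow a lift of $E_i$, forwards on $V_+$ and backwards on $V_-$. At $(y,s)$, the point $Q_i$ has covered the fraction $s$ of this edge. For $s=1$ it has reached the point $y$ of another copy $Y'\subset\widehat X_i$ of $Y$. At $(y,y')$, we let $Q_i$ be the point $y'$ of $Y'$.

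These are families of graphs in the sense of Subsection \ref{Ss-Loc}, since they arise from a constant family by pull-backs and by attaching an interval along two sections. The monodromy fixes $\Pi$, so the $L_\varphi$ are defined on the total spaces of the families $\widehat X_i$.

Let $M_i$ be the local system on $B_i$ which is the tensor product of $L_\chi(Q_i)$ and the systems (\ref{eq-lift}) for $E_3,\ldots,E_i$. For a finite list $\Phi$ of characters congruent to $1$ modulo $\m$, put
\[ \cF_{i,\varphi}:=H_1(\widehat X_i,o\sqcup Q_i;L_\varphi), \qquad \cF_{i,\Phi}:=\bigotimes_{\varphi\in\Phi}\cF_{i,\varphi}. \]
Since $L_\varphi(o)=\cO$, the maps $\ep$ give a surjection $\ep:\cF_{i,\Phi}\to\cO$.

Finally we describe the slice. Taking the cylinder part of $V_+$ at each stage gives a subspace
\[ Y^{i-1}\times[0,1)^{i-2}\subset B_i \]
with coordinates $(Q,y_3,\ldots,y_i;s_3,\ldots,s_i)$. The part where all $s_l>0$ is open in $B_i$. Intersecting with $Y^{i-1}\times\{s\}$ for a point $s\in(0,1)^{i-2}$, and then moving $s$ to $0$, defines
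\[ \cut:H_d(B_i,M)\longrightarrow H_{d-i+2}(Y^{i-1},M) \]
for any local system $M$. At $s=0$ we have $Q_i=Q\in Y$, and $E_l$ runs from $Q$ to $y_l$. There $M_i$ restricts to
\[ L_{\chi\theta_3\cdots\theta_i}\boxtimes L_{\theta_3^{-1}}\boxtimes\cdots\boxtimes L_{\theta_i^{-1}}, \]
and the inclusion $Y\subset\widehat X_i$ induces maps $\cF_{2,\varphi}\to\cF_{i,\varphi}$ compatible with $\ep$ and $\ep'$.

\step{II}{The cycles.}

The coefficients $\cF_{i,\Phi}$ supply chains along which the ends of later edges can slide. They are needed only for the induction.

\medskip\noindent
{\bf Claim.} \emph{For each $2\leq i\leq n-1$ and each list $\Phi$, there are classes}
\[ z\in H_{i-1+d_3+\cdots+d_i}(B_i,M_i\otimes\cF_{i,\Phi}), \qquad \zeta\in H_1(Y,L_{\chi\theta_3\cdots\theta_i}\otimes\cF_{2,\Phi}) \]
\emph{such that $\cut(z)$ is the image of $\zeta\times c^{d_3}\times\cdots\times c^{d_i}$, and $\ep(\zeta)$ is a unit multiple of $c^1$.}

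\medskip

Let $i=2$. The kernel of $\ep:\cF_{2,\Phi}\to\cO$ is residually unipotent. By Lemma \ref{L-van} and the long exact sequence, $c^1\in H_1(Y,L_\chi)$ lifts to a class $z=\zeta$.

Let $i\geq3$, and write $\theta:=\theta_i$ and $d:=d_i$. Apply the claim for $i-1$ to the list $\Phi$ with $\theta$ and $\theta^{-1}$ appended. Let $z'$ be a cycle representing the resulting class, and let $\zeta'$ be the accompanying class. Evaluating the two factors $\cF_{i-1,\theta}\otimes\cF_{i-1,\theta^{-1}}$, we obtain cycles
\[ z_0:=(\ep\otimes\ep)z', \qquad z_+:=(\ep'\otimes\ep)z', \qquad z_-:=(\ep\otimes\ep')z' \]
on $B_{i-1}$. The first has coefficients in $M_{i-1}\otimes\cF_{i-1,\Phi}$. For $z_\pm$ these coefficients are tensored with $L_{\theta^{\pm1}}(Q_{i-1})$.

\smallskip
{\bf (i)} (Chains in $V_\pm$.)
On the copy $Y'$, transport along $E_i$ identifies $L_\varphi$ with $L_\varphi|_Y\otimes L_\varphi(y)^{-1}\otimes L_\varphi(Q_{i-1})$. Together with (\ref{eq-lift}), this gives
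\[ M_i|_{V_\pm}=\bigl(M_{i-1}\otimes L_{\theta^{\pm1}}(Q_{i-1})\bigr)\boxtimes N_\pm, \qquad N_\pm:=L_{\chi^{-1}\theta^{\mp1}}\boxtimes L_\chi. \]
Here and below, local systems on $Y\times Y$ and maps between them are extended over the mapping cylinder $D$. At $s=0$, the system $N_\pm$ restricts to $L_{\theta^{\mp1}}$.

For $\varphi\in\Phi$, consider the local system
\[ \cG_\varphi(y,y'):=H_1(Y,y\sqcup y';L_\varphi)\otimes L_\varphi(y)^{-1} \]
on $Y\times Y$, with its map $\ep:\cG_\varphi\to\cO$. It is residually unipotent. On the diagonal the constant path gives a flat section $\mathbf{1}$, with $\ep(\mathbf{1})=1$. Concatenation of chains defines a map of local systems on $V_\pm$,
\begin{equation}\label{eq-con}
\begin{split}
 \cF_{i-1,\varphi}\boxtimes\cG_\varphi & \longrightarrow\cF_{i,\varphi}, \\
 \gamma\otimes g & \longmapsto \ep(g)\bigl(\gamma+\ep'(\gamma)E\bigr)+\ep'(\gamma)g.
\end{split}
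\end{equation}
Here $E$ is the lifted edge from $Q_{i-1}$ to $Y'$, and $\ep'(\gamma)g$ is regarded as a chain in $Y'$. At $s=0$, this map sends $\gamma\otimes\mathbf{1}$ to the image of $\gamma$ under $\widehat X_{i-1}\subset\widehat X_i$.

Put $\cG_\Phi:=\bigotimes_{\varphi\in\Phi}\cG_\varphi$. Since $d\leq1$, Lemma \ref{L-van} gives $H_d(D,N_\pm\otimes\cG_\Phi)=0$. Hence there are chains $w_\pm$ in $D$ whose boundary is the cycle $c^d\otimes\mathbf{1}$ at $s=0$. By (\ref{eq-con}), we may regard $z_\pm\times w_\pm$ as a chain in $V_\pm$ with coefficients in $M_i\otimes\cF_{i,\Phi}$. Up to a common sign, its boundary is the image of the cycle $z_\pm\times c^d$ in $U$, which has coefficients in $M_i\otimes\cF_{i-1,\Phi}$.

\smallskip
{\bf (ii)} (Closing up in $U$.)
The cycle $z_+\times c^d$ lies in the locus $q=Q_{i-1}$, $p\in Y$. By Lemma \ref{L-sli}, applied with the factor $\cF_{i-1,\theta}$ of $z'$, we can slide $q$ to $o$. Thus $z_+\times c^d$ is homologous in $U$ to
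\[ z_0\times c^0\times c^d \quad\text{in}\quad B_{i-1}\times Y\times Y\subset U. \]
Sliding $p$ with the factor $\cF_{i-1,\theta^{-1}}$, we see in the same way that $z_-\times c^d$ is homologous to $z_0\times c^d\times c^0$.

For $d=0$ these two cycles coincide. For $d=1$, the cycle $c^0\times c^1+c^1\times c^0$ is homologous to the commutator loop $[x_1,x_2]$ in the diagonal of $Y\times Y$. The system $L_\theta\boxtimes L_{\theta^{-1}}$ is trivial on the diagonal, so this loop is null-homologous. In both cases there is a chain $w_0$ in $U$ such that
\[ z:=z_+\times w_+-(-1)^d\,z_-\times w_-+w_0 \]
is a cycle in $B_i$.

\smallskip
{\bf (iii)} (The slice.)
Only $z_+\times w_+$ meets the open cylinder in $V_+$. The intersection of $w_+$ with a level $s\in(0,1)$ is homologous, up to sign, to its boundary. Hence $\cut(z)$ is the image of $\pm\cut(z_+)\times c^d$, and we may take $\zeta:=\pm(\ep'\otimes\ep)\zeta'$. Since $\ep'\equiv\ep$ modulo $\m$, the classes $\ep(\zeta)$ and $\pm\ep(\zeta')$ have the same non-zero reduction. By Lemma \ref{L-van}, $\ep(\zeta)$ is a unit multiple of $c^1$. The claim is proved.

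\step{III}{Computation on the slice.}

Put $B:=B_{n-1}\times Y$, and let $P$ be the last coordinate. Attach the last edge $E_n$ with the data $(Q_{n-1},P)$. Let $\widetilde B\to B$ be the principal $\Pi^{n-2}$-covering whose points are the choices of lifts $e_3,\ldots,e_n$ of $\bar e_3,\ldots,\bar e_n$. Such a choice identifies $H_1(X_n,\Z)$ with $H$, and $H_1(X_{n-1},\Z)$ with $A$. Giving $E_3,\ldots,E_n$ positive lengths $\ell=(\ell_3,\ldots,\ell_n)$, we obtain a continuous map
\[ \kappa_\ell:\widetilde B\longrightarrow\cT_n. \]
All these maps are homotopic. Let $\kappa$ be the one with all $\ell_i=1$. From now on we write $u$ and $\beta_i$ also for their pull-backs under $\kappa$.

By (\ref{eq-lift}) and the exactness of localization,
\[ H_*(B,M_{n-1}\boxtimes L_{\chi^{-1}})=H_*(\widetilde B,\Q)\otimes_R\cO. \]
The preimage in $\widetilde B$ of the slice $s=0$ is $S:=\widetilde Y^{n-1}/\Pi$, with coordinates $(\widetilde Q,\tilde y_3,\ldots,\tilde y_{n-1},\widetilde P)$. An element $(h_3,\ldots,h_n)\in\Pi^{n-2}$ translates $\tilde y_i$ by $-h_i$ and $\widetilde P$ by $-h_n$. Let $T$ be the $(j+2)$-dimensional torus in $S$ on which $\widetilde Q,\tilde y_3,\ldots,\tilde y_{j+2}$ and $\widetilde P$ run around the unit square, while the other $\tilde y_i$ stay at the origin.

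Take the class given by the claim for $i=n-1$ and the empty list, and form its product with $c^1$ in the variable $P$. The cut of this product is a unit multiple of $[T]$. Multiplying by a suitable element of $R\setminus\p$, we obtain
\begin{equation}\label{eq-z}
 z\in H_{n-1+j}(\widetilde B,\Q) \quad\text{with}\quad \cut(z)=\rho\,[T]\in H_{j+2}(S,\Q)
\end{equation}
for some $\rho\in R\setminus\p$. The image $\bar\rho$ of $\rho$ in $\Q[\Pi]$ is non-zero. After translating $z$ by the last factor of $\Pi^{n-2}$, we may assume that $\bar\rho$ has a non-zero constant term.

On $S$, put $F_0:=\widetilde Q-\widetilde P\in\Pi_\R$. Where $F_0=0$, the edge $E_n$ is a loop of class $e_n$. The graph then lies in $Z$, and $u=0$. So $(F_0,u)$ is admissible. We assert that
\begin{equation}\label{eq-tor}
 \bigl\langle\Omega(F_0,u)\cup\beta^{(j)},\,(h_3,\ldots,h_n)[T]\bigr\rangle=
 \begin{cases} \pm1, & h_n=0, \\ 0, & h_n\neq0, \end{cases}
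\end{equation}
with a sign independent of $h_3,\ldots,h_{n-1}$.

If $h_n\neq0$, then $\widetilde Q$ and $\widetilde P$ move on different squares. Hence $F_0$ stays in a closed half-plane, and $\Omega(F_0,u)$ vanishes on the torus.

Let $h_n=0$. Moving one end of $E_i$ around a square multiplies $x_i$ by a conjugate of $[x_1,x_2]^{\pm1}$ and fixes the other generators. The exponent does not depend on the square, and it is opposite for the two ends. So $\beta_l$ takes the value $\pm\delta_{li}$ on the circle of $\tilde y_i$, and $\beta_n$ takes opposite values $\pm1$ on the circles of $\widetilde Q$ and $\widetilde P$.

Let $t_Q,t_P\in\R/\Z$ be the normalized arc length parameters of these two points. The maps $u$ and $\pm(t_Q-t_P)$ are homotopic on the torus. Both vanish on the connected set $\{F_0=0\}=\{t_Q=t_P\}$, so they are homotopic relative to it. Hence $\Omega(F_0,u)$ is pulled back from the $(t_Q,t_P)$-torus. Its value there is, up to sign, the winding number of $F_0$ along the circle $t_Q-t_P=1/2$ of opposite points of the square. This number is one, and (\ref{eq-tor}) follows.

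By (\ref{eq-z}) and (\ref{eq-tor}),
\begin{equation}\label{eq-non}
 \bigl\langle\Omega(F_0,u)\cup\beta^{(j)},\cut(z)\bigr\rangle=\pm(\text{constant term of }\bar\rho)\neq0.
\end{equation}

\step{IV}{A linear model for $f$.}

Fix a compact set $K\subset\widetilde B$ which carries $z$. By Lemma \ref{L-spl}, the zero set of $f\circ\kappa_\ell$ is independent of $\ell$. Hence the pairs $(f\circ\kappa_\ell,u)$ are all admissible, and they all define the class $\kappa^*\Omega(f,u)$.

For $v\in\widetilde X_{n-1}$, take a path from the base point to $v$ and regard it as a $1$-chain of $X_{n-1}$, subdividing an edge if necessary. Let $J_\ell(v)\in A_\R$ be its orthogonal projection to the space of cycles. The class $e_n$ is the sum of $E_n$ and a path from $\widetilde P$ to $\widetilde Q_{n-1}$. Thus
\[ (f\circ\kappa_\ell)(a)=\bigl(J_\ell(\widetilde Q_{n-1})-J_\ell(\widetilde P),\,a\bigr)_{X_n} \qquad (a\in A). \]
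Interpolating linearly between this inner product and the standard one on $A_\R$, we may replace $f\circ\kappa_\ell$ by $J_\ell(\widetilde Q_{n-1})-J_\ell(\widetilde P)$.

Define $J:\widetilde X_i\to H_1(X_i,\R)$ inductively as follows. On $\widetilde Y$ it is the inclusion of the grid. It is extended from $\widetilde X_{i-1}$ to $\widetilde X_i$ so as to be $H_1(X_i,\Z)$-equivariant and affine on each lift of $E_i$. If we let $\ell_{n-1},\ell_{n-2},\ldots,\ell_3$ tend to infinity in this order, then $J_\ell$ tends to $J$, uniformly on compact sets of parameters. Indeed, the orthogonal complement of $H_1(X_{i-1},\R)$ in $H_1(X_i,\R)$ is spanned by a cycle
\[ \nu=E_i+(\text{a chain in }X_{i-1}), \]
which is independent of $\ell_i$ and has square norm $\ell_i+O(1)$. If a path covers the signed fraction $t$ of $E_i$, then its component along $\nu$ is $(t+O(1/\ell_i))\nu$. Its component in $H_1(X_{i-1},\R)$ depends only on its part in $X_{i-1}$.

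Put
\[ F:=J(\widetilde Q_{n-1})-J(\widetilde P)=(F_0,\eta)\in\Pi_\R\oplus\R^{n-3}=A_\R. \]
On $S$, the component $F_0$ is the map of Step III. The component $\eta=\eta_{n-1}$ is given recursively by
\begin{equation}\label{eq-hei}
 \eta_i=(\eta_{i-1},0) \ \text{ on } U, \qquad \eta_i=\bigl((1-s)\eta_{i-1},\pm s\bigr) \ \text{ on } V_\pm,
\end{equation}
where $s=1$ on the part $Y\times Y$ of $D$.

If $F=0$, then (\ref{eq-hei}) shows that the point lies in $U$ at every stage. So $Q_{n-1}\in Y$, and $\widetilde Q_{n-1}=\widetilde P$. As in Step III, this implies $u=0$. Hence $(F,u)$ is admissible, and $F$ is bounded away from zero on the compact set $K\cap\{u=1/2\}$. For suitable $\ell$, the linear homotopy from $J_\ell(\widetilde Q_{n-1})-J_\ell(\widetilde P)$ to $F$ is therefore admissible on $K$. We conclude that
\begin{equation}\label{eq-mod}
 \langle\Omega_j,\kappa_*z\rangle=\bigl\langle\Omega(F,u)\cup\beta^{(j)},z\bigr\rangle.
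\end{equation}

\step{V}{Conclusion.}

For small $\delta>0$, the map $F^\delta:=(F_0,\eta-(\delta,\ldots,\delta))$ is admissibly homotopic to $F$ on $K$. By (\ref{eq-hei}), the equation $\eta=(\delta,\ldots,\delta)$ holds exactly on one slice $S\times\{s(\delta)\}$. Here $s(\delta)\in(0,1)^{n-3}$ tends to $0$ with $\delta$. Near this slice, $\eta$ is a function of $s$ alone, and it is a local diffeomorphism.

Compute $\Omega(F^\delta,u)$ with a ray contained in $\Pi_\R$. This exhibits it as the product of the Thom class of the slice and the class $\Omega(F_0,u)$ on the slice. So the right-hand side of (\ref{eq-mod}) equals, up to sign, the value of $\Omega(F_0,u)\cup\beta^{(j)}$ on the intersection of $z$ with $S\times\{s(\delta)\}$.

For all small $\delta$, these intersections represent $\cut(z)$ in one compact subset $K_S$ of $S$. The pair $(F_0,u)$ is admissible on $K_S\times\{0\}$, and hence on $K_S\times\{s\}$ for all small $s$. We can therefore move $s(\delta)$ to $0$, and (\ref{eq-non}) gives
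\[ \langle\Omega_j,\kappa_*z\rangle\neq0. \]
A non-zero multiple of $z$ comes from an integral class. Lemma \ref{L-fin} now proves the theorem for $\IO_n$, since $k=n-1+j$ runs from $n-1$ to $2n-4$.

Our graphs have the base point $o$. Hence $\kappa_*$ factors through $H_k(\IA_n,\Z)$. The map $H_k(\IA_n,\Z)\to H_k(\IO_n,\Z)$ is $\Z[A]$-linear, so the resulting class of $\IA_n$ also generates a free module.

It remains to treat $H_{2n-3}(\IA_n,\Z)$. By \cite{BB1}, $\IO_n$ has cohomological dimension $2n-4$. The spectral sequence of $1\to F_n\to\IA_n\to\IO_n\to1$ then gives an equivariant isomorphism
\[ H_{2n-3}(\IA_n,\Z)\cong H_{2n-4}(\IO_n,\Z)\otimes H. \]
Since $A$ fixes $e_1$, the tensor product of our class of degree $2n-4$ with $e_1$ generates a free $\Z[A]$-module. Theorem \ref{T-main} is proved. $\square$

\section{Some Applications}\label{S-App}

\subsection{Finiteness properties}

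The following applies, in particular, to every term of the Andreadakis--Johnson filtration of $\IA_n$, because that filtration is central.

\begin{cor}\label{C-FP}
Let $n\geq3$, and let $G$ be $\IA_n$ or $\IO_n$. Let $\Gamma$ be a subgroup of $G$ which has finite index or contains a term of the lower central series. Then $H_k(\Gamma,\Q)$ is infinite-dimensional for some $k\leq n-1$. Hence $\Gamma$ is not of type $\mathrm{FP}_{n-1}$ over $\Q$.
\end{cor}

\begin{proof}
If the index is finite, the transfer shows that $H_k(\Gamma,\Q)$ maps onto $H_k(G,\Q)$. So it is infinite-dimensional in all the degrees of Theorem \ref{T-main}.

Suppose that $\Gamma$ contains a term of the lower central series. The group $G$ is finitely generated \cite{Mag}, and subgroups of nilpotent groups are subnormal. Hence there is a chain
\[ \Gamma=\Gamma_0\lhd\Gamma_1\lhd\cdots\lhd\Gamma_m=G \]
whose quotients are finitely generated nilpotent groups, and so are of type $\mathrm{FP}_\infty$. If $H_k(\Gamma_l,\Q)$ is finite-dimensional for all $k\leq n-1$, the Hochschild--Serre spectral sequence gives the same for $\Gamma_{l+1}$. By Theorem \ref{T-main} this property fails for $G$. Thus it fails for $\Gamma$.
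\end{proof}

\subsection{The Johnson homomorphism and stable ranges}

\begin{cor}\label{C-alg}
Let $n\geq3$ and $n-1\leq k\leq 2n-3$. Then the kernel of
\[ (\tau_1)_*:H_k(\IA_n,\Z)\longrightarrow\Lambda^kV \]
has infinite rank. Moreover, the action of an elementary matrix on $H_k(\IA_n,\Q)$ satisfies no non-zero polynomial equation, and $H_k(\IA_n,\Q)$ is not a sum of finite-dimensional representations of $\GL(n,\Z)$.
\end{cor}

\begin{proof}
The first assertion holds because $\Lambda^kV$ has finite rank. By Theorem \ref{T-main}, some class has linearly independent translates under the powers of the elementary matrix $e_n\mapsto e_n+e_1$. All elementary matrices are conjugate in $\GL(n,\Z)$, so this proves the other two assertions.
\end{proof}

For $k\geq2$, Corollary \ref{C-alg} applies with $n=k+1$. Thus any range $n\geq n(k)$ in which $H_k(\IA_n,\Q)$ is finite-dimensional, or is an algebraic representation, must have $n(k)\geq k+2$.

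\end{document}
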